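\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{{\rm g}}
\newcommand{\Gv}{G^\vee}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Gr}{{\rm Gr}}
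\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hitch}{{\bf Hitch}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The analytic Langlands correspondence over the real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple group of adjoint type and $X$ a real curve of genus $\ge 3$ with real points. We determine the joint spectrum of the Hecke operators and quantum Hitchin Hamiltonians on the $L^2$ space of real $G$-bundles on $X$, for arbitrary real forms of $G$ on the ovals. Each real form gives rise to a spherical conjugacy class in the non-neutral component of the L-group. The spectrum is pure point. It consists exactly of the opers which descend to $X/\tau$ away from the ovals, jump across each oval by an element of the closure of this class, and have monodromy along the oval in the connected centralizer of the jump.
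\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The {\bf analytic Langlands correspondence} of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2,EFK3,EFK4} seeks to describe the spectrum of Hecke operators on square-integrable half-densities on the moduli of $G$-bundles over a local field. Over $\C$ the conjectured answer is the set of opers with real monodromy. Over $\R$ a bundle determines a real form of $G$ on each oval of the curve, and spectral opers should satisfy a boundary condition depending on this form. Gaiotto and Witten \cite{GW} studied the problem using gauge theory, and \cite{EFK4}, Section 4 proposes boundary conditions for $GL_1$ and $PGL_2$. We know of no proposal in the literature for a general real form.

In this paper we find the boundary condition for every real form of every simple adjoint group, and prove that it characterizes the spectrum.

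\subsection{Summary of the main results}
Let $G$ be a simple complex group of adjoint type, $\Gv$ its simply connected dual group, and $\Lambda^+$ the set of dominant weights of $\Gv$. Fix an inner class of real forms of $G$, i.e., a diagram automorphism $s$ with $s^2=1$. Let $X$ be a compact Riemann surface of genus $\g\ge2$ with an antiholomorphic involution $\tau:x\mapsto\bar x$. Its ovals are $C_1,\dots,C_n$, where $1\le n\le\g+1$.

Choose real forms $\sigma_1,\dots,\sigma_n$ in the inner class. Let $\Bun$ be the real analytic stack of real $G$-bundles having the form $\sigma_i$ along $C_i$ (\cite{EFK4}, Subsection 4.4). The regularly stable bundles form a manifold $\Bun^\circ$ of dimension $d=(\g-1)\dim G$. Let $\cH$ be the space of square-integrable half-densities on it.

Fix a real theta characteristic $K_X^{1/2}$. By an oper we mean a $\Gv$-oper in the corresponding component. Near $C_i$ choose a real coordinate $z\in\C/\Z$ such that $dz$ is locally the square of a real section of $K_X^{1/2}$. There an oper has the canonical form $\partial_z+f+v(z)$, with $f$ principal nilpotent and $v$ periodic. Let $c_i\in\Gv$ be the monodromy of this operator along $C_i$.\footnote{It is the monodromy of the oper, multiplied by the central element $(2\rho)(-1)$ if the real line bundle $K_X^{1/2}|_{C_i}$ is nontrivial.}

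As in \cite{EFK4}, let ${}^LG=\Gv\rtimes\{1,\delta\}$, where $\delta$ is the composition of $s$ with the Chevalley involution. An {\bf L-oper} is an oper $\chi$ together with a descent of its restriction to $X\setminus X(\R)$ to an ${}^LG$-local system on the interior of $X/\tau$. In local trivializations the descent is a horizontal function
$$
\Phi(x)\in\Gv\delta,\qquad \Phi(\bar x)=\Phi(x)^{-1}\qquad (x\notin X(\R)),
$$
on which gauge transformations act by $\Phi(x)\mapsto g(x)\Phi(x)g(\bar x)^{-1}$. The {\bf jump} across $C_i$ is $u_i=\lim_{\Im z\to0+}\Phi$. It commutes with $c_i$.

For an $s$-stable set $J$ of vertices of the Dynkin diagram, put
$$
\Lambda_J^+=\{\la\in\Lambda^+:\ s\la=\la,\ \la\perp J\}.
$$
Let $J_\sigma$ be the set of black vertices in the Satake diagram of a real form $\sigma$, and $\Lambda^+_\sigma=\Lambda^+_{J_\sigma}$. In Section \ref{S2} we attach to $\sigma$ a $\Gv$-conjugacy class $\cO_\sigma\subset\Gv\delta$, independent of $X$. It is spherical, and its dimension is that of the symmetric space of $\sigma$. The coordinate ring of its universal cover is $\bigoplus_{\la\in\Lambda_\sigma^+}V_\la$.

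\begin{definition}
An L-oper is {\bf balanced} if for every $i$
$$
u_i\in\overline{\cO}_{\sigma_i}\qquad\text{and}\qquad c_i\in Z_{\Gv}(u_i)^\circ .
$$
\end{definition}

Let $H_{x,\bar x,\la}$ be the Hecke operator at a pair of conjugate points. Let $\Delta_\la(g\delta)=\langle v_\la^*,g^{-1}v_\la\rangle$, where $v_\la\in V_\la$ is a highest vector and $v^*_\la$ the dual weight vector.

\begin{theorem}\label{main}
(i) The space $\cH$ is an orthogonal sum of finite dimensional spaces $\cH_{\chi,\Phi}$ labeled by L-opers. On $\cH_{\chi,\Phi}$ the quantum Hitchin Hamiltonians act by $\chi$, and $H_{x,\bar x,\la}$ acts by $\kappa_\la\Delta_\la(\Phi(x))$, where $\kappa_\la\ne0$ is a universal constant.

(ii) If $\cH_{\chi,\Phi}\neq0$, then $(\chi,\Phi)$ is balanced.

(iii) If $\g\ge3$, then $\cH_{\chi,\Phi}\ne0$ for every balanced L-oper. The same is true for $\g=2$ if $G$ is not of type $A_1$, $B_{2m}$ or $C_{2m}$.
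\end{theorem}

We do not compute the multiplicities $\dim\cH_{\chi,\Phi}$, and we leave (iii) open in the excluded cases of genus $2$. The class $\cO_\sigma$ is defined by a limiting procedure. We do not tabulate it, but its properties often identify it.

\begin{example}
1. If $\sigma$ is compact, then $\cO_\sigma$ is a point and $c_i$ is unconstrained.

2. Let $\sigma$ be $PGL_N(\R)$. Then $\Gv\delta$ is the space of bilinear forms of determinant $1$. By \eqref{square} below, $\cO_\sigma$ is an orbit of forms $\omega+v\otimes v$ with $\omega$ skew and $v\neq0$. For $N=2$ an L-oper is thus balanced along $C_i$ in one of two ways. Either $v\ne0$ and $c_iv=v$, which is the unipotence condition of \cite{EFK4}, Subsection 4.5, or $v=0$ and $c_i$ is arbitrary. The second possibility is absent from the conjecture made there. It accounts for the kernel of the Hecke operators at points of $C_i$.

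3. For the two noncompact forms of $E_8$, comparison with the tables of \cite{Co} shows that $\cO_\sigma$ is the unipotent class $3A_1$ or $4A_1$, of dimension $112$ or $128$.
\end{example}

\subsection{Earlier work and the method of proof}
For $PGL_2$ in genus $0$ with real marked points, \cite{EFK3,EFK4} show that spectral opers are balanced, and prove the converse for four and five points. Over $\C$, Ambrosino and Teschner \cite{AT} treat $PGL_2$ in genus $0$ by separation of variables. Polishchuk \cite{P} proved compactness of Hecke operators for $PGL_2$ in any genus. Like \cite{EFK3} and \cite{P}, we use that long Hecke correspondences are dominant.

We extract $\Phi$ from the tensor structure on Hecke operators, in the spirit of V.~Lafforgue's excursion operators \cite{L}. The passage from non-real to real points is modeled on Nadler's specialization \cite{N}. Our analysis combines the contraction of very unstable strata, due to Drinfeld and Gaitsgory \cite{DG}, with a smoothing estimate of the kind found in \cite{CNSW}.

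For (iii) we do not construct eigenfunctions. The geometric Langlands equivalence \cite{GLC} implies that being spectral is a Zariski closed condition on the monodromy. A point count shows that balanced monodromies lie in finitely many irreducible families of dimension $d$. Finally, a valuation argument shows that spectral L-opers are Zariski dense in each family. This last step builds on the relation between WKB asymptotics and buildings found in \cite{KNPS}.

\subsection{Structure of the paper}
In Section \ref{S2} we study the algebra of Hecke operators and define $\cO_\sigma$. In Section \ref{S3} we prove (i) and (ii). Section \ref{S4} concerns the algebraic geometry of monodromy, and Section \ref{S5} the asymptotics of opers. Part (iii) is proved in Section \ref{S6}.

Throughout, $B^\vee=T^\vee N^\vee$ is the standard Borel subgroup of $\Gv$ and $\ft={\rm Lie}\,T^\vee$. We write $W$ for the Weyl group and $w_J$ for the longest element of $W_J$. The element $\delta$ acts on $\ft$ by $-s$.

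\section{Hecke operators over $\R$}\label{S2}

\subsection{Kernels}
A {\bf chart} is a submersion from a real analytic manifold to $\Bun$. Open substacks of finite type have the form $Z/GL_N$, and by Hilbert 90 the chart $Z(\R)$ reaches all their real points. For $U\subset\Bun$ open, let $\cE(U)$ be the space of generalized half-densities on $U$. These are compatible families of distributional sections of the pullbacks of $|K_\Bun|^{1/2}$ to charts. Put $\cE=\cE(\Bun)$. The algebra $\cA$ of functions on opers acts on $\cE$ by quantum Hitchin Hamiltonians.

Let $D$ be a point $x\in C_i$ or a pair $x+\bar x$ of non-real points. The affine Grassmannian $\Gr_D$ and the arc group $G_D$ are defined over $\R$; in the first case we use the form $\sigma_i$. A {\bf kernel} is a $G_D(\R)$-invariant distribution on $\Gr_D(\R)$, with the critical twist, supported on a subscheme of finite type.

As in \cite{BK}, kernels form an algebra under convolution. They act on $\cE$ by the continuous operators
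$$
(k\xi)(P)=\langle k,\ g\mapsto\xi(Pg)\rangle .
$$
This formula makes sense on a chart of the stack of bundles with a high level structure at $D$. There $P\mapsto Pg$ is a submersion for each $g$, so $\xi(\cdot\,g)$ is a smooth distribution-valued function of $g$. Kernels at disjoint divisors commute. All the kernels below depend smoothly on $D$, so by continuity they all commute.

Each $G_D$-orbit carries an invariant twisted volume form $\omega$, which is regular on a resolution of its closure (\cite{BD,BK}). The measures $|\omega|$ are the kernels of the Hecke operators $H_{x,\la}$ and $H_{x,\bar x,\la}$. They are multiplicative in $\la$, since convolution maps are birational.

\subsection{Cycles}
We use two known results. The first is the following.

\begin{theorem}[\cite{BD}, Sections 5 and 8; see also \cite{R}]\label{BD}
The category of equivariant right $D$-modules on $\Gr$ at the critical level is ${\rm Rep}\,\Gv$, via $V\mapsto\cI_V$. The space of invariant global sections of $\cI_V$ is the space $V_{\mathcal P}$ of sections of the twist of $V$ by the tautological $\Gv$-bundle over opers on the disc. This identification respects tensor products and the connections along $X$. For $V=V_\la$, the line given by the oper reduction corresponds to $\omega$. Functions on opers on the disc act on $\Bun$ through $\cA$.
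\end{theorem}

The second is Kashiwara's theorem \cite{K1}. If $\mathcal M$ is regular holonomic on a smooth real variety $Z$, and $i:Z(\R)\to Z(\C)$ is the inclusion, then
\begin{equation}\label{Kash}
R\mathcal Hom_D(\mathcal M,\mathcal Db)=i^!\,{\rm Sol}(\mathcal M)\otimes{\rm or}\,[\dim Z],
\end{equation}
where $\mathcal Db$ is the sheaf of distributions. In particular, for a locally closed embedding $j$ the modules $\mathcal M$ and $H^0j_!\mathcal M$ have the same distribution solutions.

Let $V$ be a representation of $\Gv$ if $D=x$, and of $\Gv\times\Gv$ if $D=x+\bar x$. A {\bf cycle} for $V$ is a $G_D(\R)$-equivariant morphism of twisted $D$-modules $c:\cI_V\to\mathcal Db$ on $\Gr_D(\R)$. It sends elements of $V_{\mathcal P}$ to kernels. It is determined by these kernels, because $V_{\mathcal P}$ generates $\cI_V$.

\begin{lemma}\label{cycles}
Let $V$ be irreducible. If the corresponding orbit has no real points, then $V$ has no nonzero cycles. Otherwise the space of cycles is spanned by a cycle $c$ with $c(\omega)=|\omega|$.
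\end{lemma}

\begin{proof}
The Satake category is semisimple, so $\cI_V$ is the $H^0j_!$-extension from the orbit. Hence cycles can be computed on the orbit. Its real points are homogeneous under $G_D(\R)$. So if they exist, there is exactly one cycle with $c(\omega)=|\omega|$ on the orbit.

The difference $c(\omega)-|\omega|$ is an invariant distribution supported on smaller orbits. For the orbit of $\la$, it has weight $-\langle\la,\rho\rangle$ under loop rotation. An invariant distribution supported on the orbit of $\mu<\la$ has weights $\ge-\langle\mu,\rho\rangle$, since transversal derivatives raise the weight. So the difference vanishes.
\end{proof}

The twisted product of two cycles, integrated along the fibers of the convolution map, is a cycle $c_1c_2$ for $V_1\otimes V_2$. It satisfies $(c_1c_2)(v_1\otimes v_2)=c_1(v_1)*c_2(v_2)$. Therefore
$$
\cR_D=\bigoplus_{V\text{ irreducible}}V\otimes\{\text{cycles for }V\}
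$$
is a commutative algebra with an action of $\Gv$, respectively $\Gv\times\Gv$. Its highest weight vectors span a monoid algebra, so it is a finitely generated domain.

Cycles are constant in $x$ in a local coordinate. So the twist of $\cR_D$ by the universal oper acts on $\cE$, horizontally in $x$. In other words, we have an operator-valued horizontal section of the bundle with fiber ${\rm Spec}\,\cR_D$.

\subsection{Non-real points}

\begin{proposition}\label{bulk}
We have ${\rm Spec}\,\cR_{x+\bar x}\cong\Gv\delta$. The resulting operator-valued horizontal function $\Phi(x)\in\Gv\delta$ satisfies $\Phi(\bar x)=\Phi(x)^{-1}$ and $H_{x,\bar x,\la}=\kappa_\la\Delta_\la(\Phi(x))$.
\end{proposition}

\begin{proof}
By Lemma \ref{cycles}, $\cR=\bigoplus_\la V_\la\boxtimes V_{s\la}$. The basic cycle $c_\la$ is a nondegenerate sesquilinear pairing on $\cI_{V_\la}$. Hermitian duality commutes with exterior products and proper direct images \cite{K2}. So $c_\la c_{\la^*}$ is nondegenerate on $\cI_{V_\la\otimes V_\la^*}$, hence nonzero on its unit summand.

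Thus $\cR$ has no nonzero proper invariant ideals, and its spectrum is homogeneous. Since $\cR$ is the regular representation of each factor $\Gv$, the spectrum is a bitorsor.

Exchanging $x$ and $\bar x$ defines an involution $\iota$ of this bitorsor which interchanges the two actions. There is a unique point $\delta'$ which normalizes $T^\vee$ and at which all the normalized highest weight vectors equal $1$. It is fixed by $\iota$, so it defines an involution of $\Gv$ acting on $\ft$ by $-s$. All such involutions are $T^\vee$-conjugate to $\delta$. Identifying the appropriate conjugate of $\delta'$ with $\delta$ turns $\iota$ into inversion, and the highest weight vectors into multiples of $\Delta_\la$.
\end{proof}

\begin{lemma}\label{miura}
For any oper $\chi$ and any local horizontal $\Phi$, the functions $\Delta_\la(\Phi(x))$ are not identically zero. They determine $\chi$ and $\Phi$, even for families over a finite dimensional $\C$-algebra.
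\end{lemma}

\begin{proof}
Regard $x,\bar x$ as independent variables. We have $\partial_x\Phi=-(f+v)\Phi$, and this vector field is nowhere tangent to a Bruhat cell other than the open one. So generically $\Phi=n_1h\delta n_2$ with $n_j\in N^\vee$, $h\in T^\vee$, and $\Delta_\la(\Phi)=\la(h)^{-1}$.

Since $h\delta n_2\delta$ lies in the opposite Borel subgroup, $n_1^{-1}$ transforms the oper into $\partial_x+f-\partial_xh\cdot h^{-1}$. By uniqueness of the canonical form, $h$ determines $v$ and $n_1$. In the same way it determines $n_2$.
\end{proof}

\begin{corollary}\label{nonzero}
If $0\ne\xi\in\cE$, then $H_{x,\bar x,\la}\xi\ne0$ for $x$ in a dense open set.
\end{corollary}

\begin{proof}
The derivatives of $\Delta_\la(\Phi(x))$ at a given point are elements of $\cA\otimes\C[\Gv\delta]$. By Lemma \ref{miura} they have no common zero, so they generate the unit ideal.
\end{proof}

\subsection{Real points}
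Let $x$ lie on an oval with real form $\sigma$. The orbit of $\la$ has real points exactly when $\la\in\Lambda_\sigma^+$. So $Y_\sigma={\rm Spec}\,\cR_x$ is an affine spherical variety, with
$$
\C[Y_\sigma]=\bigoplus_{\la\in\Lambda^+_\sigma}V_\la,\qquad y_\la y_\mu=y_{\la+\mu},
$$
where $y_\la$ are the highest weight vectors. We obtain an operator-valued horizontal function $y(x)\in Y_\sigma$ on the oval, with $H_{x,\la}=y_\la(y(x))$. It is periodic in $z$, since the construction is invariant under translations.

\begin{proposition}\label{boundary}
There is a finite equivariant morphism $\pi:Y_\sigma\to\Gv\delta$, depending only on $\sigma$, such that $\lim_{\Im z\to0+}\Phi=\pi(y)$. Moreover,
\begin{equation}\label{square}
\kappa_\la\,\pi^*\Delta_\la=y_\la^2,\qquad\la\in\Lambda_\sigma^+ .
\end{equation}
\end{proposition}

\begin{proof}
Consider the Beilinson--Drinfeld Grassmannian over pairs $(z_1,z_2)$, with the real structure whose real points lie over the pairs $(a+ib,a-ib)$. Convolution defines a $D$-module $\cI$ on it, equal to $\cI_V\boxtimes\cI_{V'}$ off the diagonal and to $\cI_{V\otimes V'}$ on it. Convolution also extends the sections $v(z_1)\otimes v'(z_2)$, for $v\in V_{\mathcal P}$ and $v'\in V'_{\mathcal P}$, across the diagonal.

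A cycle $c$ for $V\boxtimes V'$ is a solution of $\cI$ over $b>0$. By \eqref{Kash}, the distributions $c(m)$, $m\in\cI$, are extendable across $b=0$. The module $\cI$ is a proper direct image of a locally constant family, so it is coherent over fiberwise differential operators. Hence $c(m)$ satisfies an equation $\partial_b^kc(m)=\sum_{j<k}A_j\partial_b^jc(m)$ with fiberwise $A_j$. By \cite{H}, Theorem 4.4.8, it is a smooth distribution-valued function of $b\ge0$. The value at $b=0$ is a cycle for $V\otimes V'$ at a real point.

This defines an equivariant map $\pi^*:\C[\Gv\delta]\to\C[Y_\sigma]$. It is multiplicative because convolution of kernels is continuous.

The family of Schubert varieties of type $(\la,\la)$ is smooth along the orbit of $2\la$ in the special fiber, and $\omega$ extends to a fiberwise volume form there. This gives \eqref{square}. So $\C[Y_\sigma]^{N^\vee}$ is finite over the $N^\vee$-invariants in the image of $\pi^*$. Taking Cartan components of products, we see that $\pi$ is finite.
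\end{proof}

\begin{definition}
The class $\cO_\sigma$ is the image under $\pi$ of the open orbit of $Y_\sigma$. Thus $\overline\cO_\sigma=\pi(Y_\sigma)$.
\end{definition}

\subsection{The orbits in $Y_\sigma$}
The ideal of an orbit closure is prime. So the closure has coordinate ring $\bigoplus_{\la\in\Lambda_J^+}V_\la$ for some $s$-stable $J\supset J_\sigma$. We denote this orbit by $Y_J$, and put $\ft_J=\ker(w_J+1)\subset\ft$.

\begin{lemma}\label{orbits}
Let $Y_J$ be an orbit and $\la$ an interior element of $\Lambda_J^+$.

(i) The stabilizer of $y\in Y_J$ is $Z_{\Gv}(\pi(y))^\circ$.

(ii) We have $s=-w_J$ on the span of $J$. In particular, $s=1$ on $\ft_J$.

(iii) Let $\nu\in\ft_\R$ be fixed by $w_Js$ and killed only by roots in the span of $J$. Then $w\nu$ is dominant for some $w\in W$ which preserves $J$ and commutes with $w_Js$.

(iv) If $y\in Y_\sigma$ is fixed by $\exp\ft_J$ and $\Delta_\la(\pi(y))\ne0$, then $y\in Y_J$.
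\end{lemma}

\begin{proof}
(i) Let $H$ be the stabilizer. The variety $\Gv/H^\circ$ is quasi-affine and spherical. Each of its highest weights has a multiple in $\Lambda_J^+-\Lambda_J^+$, hence lies in $\Lambda_J^+$. So $\C[\Gv/H^\circ]=\C[\overline Y_J]$, and $H=H^\circ$. It remains to use that $\pi$ is finite.

(ii) Let $LN_J$ be the standard parabolic subgroup of type $J$. By the local structure theorem \cite{BLV}, $\{y_\la\ne0\}\cong N_J\times S$, where $S$ is an affine spherical $L$-variety. Let $L_0\subset L$ be the common kernel of the characters in $\Lambda_J^+$. The functions $y_\mu$, $\mu\in\Lambda_J^+$, give an equivariant map $S\to L/L_0$. It is an isomorphism on $S_0=S\cap\overline Y_J$, which is therefore the unique closed $L$-orbit.

On $\{y_\la\ne0\}$ we can write $\pi(y)=n_1\,l\delta\,n_2$ with $n_j\in N_J$ and $l\in L$. The map $y\mapsto l\delta$ factors through an $L$-equivariant map $S\to L\delta$, which is finite by \eqref{square}. For a point of $S_0$, the element $l\delta$ centralizes $[L,L]\subset L_0$. So $l\delta\in T^\vee\dot w_J\delta$ and $-w_Js=1$ on the span of $J$.

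(iii) By the proof of (ii), the class $\pi(Y_J)$ meets $B^\vee\dot w_J\delta B^\vee$ densely. By \cite{CLT}, Section 2, the Bruhat cell meeting a twisted class densely is labeled by the unique longest element of a twisted class in $W$. In our notation this says that $w_Js$ is the unique shortest element of its $W$-conjugacy class.

Choose $w$ with $w\nu$ dominant and $J'=wJ$ a set of simple roots. The element $ww_Jsw^{-1}$ fixes $w\nu$ and equals $-1$ on $J'$, so it is $w_{J'}s$. This has the same length as $w_Js$, so $J'=J$.

(iv) The space $\ft_J$ contains the half-sum of the positive coroots of $L$, which is regular in $L$. Both $l\delta$ and $\dot w_J\delta$ centralize it, so $l\delta\in T^\vee\dot w_J\delta$. Thus $l\delta$ centralizes $\ker(w_Js+1)$, which is the Lie algebra of a maximal torus of $L_0$. By finiteness, this torus fixes the image of $y$ in $S$. The $L_0$-orbit of the image is then closed, and so is its $L$-orbit. Hence the image lies in $S_0$, and $y\in N_JS_0\subset Y_J$.
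\end{proof}

For $J=J_\sigma$, the proofs of (i) and (ii) give the coordinate ring of the universal cover of $\cO_\sigma$ and the dimension stated in the introduction.

\section{The spectral decomposition}\label{S3}

\subsection{Very unstable bundles}
Let ${\rm hn}(P)$ be the Harder--Narasimhan coweight of $P$. Consider the open substacks
$$
U_k=\{P\in\Bun:\ {\rm hn}(P)\le(2\g-2+k)\rho^\vee\},\qquad k\ge0,
$$
where $\rho^\vee$ is the half-sum of the positive coroots of $G$. The complement of $U_0$ has codimension $\ge2$.

Each $U_k$ is the image of a relatively compact open subset of one of its charts. Indeed, a real bundle degenerates over $\R$ to a polystable bundle for a Levi subgroup, with the same coweight. Such bundles come from Yang--Mills connections and form compact families \cite{AB,BGH}.

We say that $\xi\in\cE(U)$ is of Sobolev class $W^{r,p}$ if it is locally of this class on charts.

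\begin{lemma}\label{deep}
(i) The restriction $\cE(U_k)\to\cE(U_0)$ is injective.

(ii) There is $p_k>1$ such that for $1\le p<p_k$ and $r\le0$, an element of $\cE(U_k)$ which is of class $W^{r,p}$ on $U_0$ is of this class on $U_k$. For $r=0$ the same holds for measurable half-densities on $\Bun^\circ$.
\end{lemma}

\begin{proof}
We prove both statements near $P\notin U_0$ by induction on ${\rm hn}(P)$. Let $\gamma\ne0$ be the sum of the fundamental coweights of the simple roots $\alpha$ with $\langle\alpha,{\rm hn}(P)\rangle>2\g-2$. The nilradical of the corresponding parabolic reduction of $P$ has no $H^1$, so the reduction splits over $\R$. Thus $\gamma$ acts on $P$, and $\ad P=\bigoplus E_j$ with $H^1(E_j)=H^0(E_{-j})=0$ for $j>0$. Put
$$
e=\sum_{j>0}j\deg E_j,\qquad e'=\sum_{j>0}j\,h^1(E_{-j})=e+(\g-1)\sum_{j>0}j\operatorname{rk}E_j>e .
$$
An equivariant slice gives a chart which is a neighborhood of $0$ in $H^1(E_0)\oplus H^1(E_{<0})$. Here $t\in(0,1]$ acts on $H^1(E_{-j})$ by $t^j$. By Riemann--Roch, the determinant of the tangent complex has weight $2e$. So $\xi(t\cdot x)=t^{-e}\xi(x)$.

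The points outside $H^1(E_0)$ have smaller coweight, and the induction hypothesis applies to them. A distribution supported on $H^1(E_0)$ has homogeneous components of degree $\le-e'<-e$. This proves (i).

For a suitable cutoff $\eta$ supported away from $H^1(E_0)$, we have $\xi=\sum_{l\ge0}2^{le}(\eta\xi)(2^l\cdot x)$ near $0$ outside $H^1(E_0)$. The $W^{r,p}$ norm of the $l$-th term is $O(2^{l(e-e'/p)})$. This is clear for integers $r\le0$, and follows by interpolation for all $r\le0$. For $p<e'/e$ the series converges to a homogeneous distribution, which equals $\xi$ by the argument for (i). Only finitely many pairs $(e,e')$ occur in $U_k$.
\end{proof}

\subsection{Smoothing}
For $\bx=(x_1,\dots,x_m)$ with all $x_j,\bar x_j$ distinct, let $H_\bx=\prod_jH_{x_j,\bar x_j,2\rho^\vee}$. This operator is given by a positive symmetric measure, and it preserves the connected components of $\Bun$.

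The map from the variety of modifications of $P$ to $\Bun$ is a submersion at $Q$ if and only if no nonzero Higgs field is regular on both $P$ and $Q$. For $m$ large this holds for every $P\in U_0$ and generic $Q$. Indeed, a Higgs field on $P$ which is nonzero at $x_j$ acquires a pole under a generic modification at $x_j$. Both the dimension of the space of Higgs fields and the number of their zeros are bounded on $U_0$, so all of them can be removed successively.

We fix such an $m$, and a $k$ such that these modifications take $U_0$ into $U_k$.

\begin{lemma}\label{smooth}
Let $1<p<\infty$. There is $\epsilon>0$ such that for $r\le0$ the operator $H_\bx$ takes the class $W^{r,p}$ on $U_k$ continuously to the class $W^{r+\epsilon,p}$ on $U_0$.
\end{lemma}

\begin{proof}
Choose an equivariant resolution of the Schubert variety, a partition of unity, and local lifts to a chart $Z(\R)$ of $U_k$. Average these lifts over a ball in $GL_N(\R)$. Then $H_\bx$ is locally a finite sum of operators
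$$
(T\xi)(y)=\int\xi(\mu(y,g))\,a(y,g)\,dg,
$$
where $a$ is smooth with compact support and $\mu$ is a real analytic submersion. Such an operator is bounded on every $W^{r,p}$.

Let $\mathcal J$ be the sum of squares of the maximal minors of $\partial_g\mu$. By the choice of $m$, for no $y$ does $\mathcal J(y,\cdot)$ vanish on an open set. By Weierstrass preparation, the measure of $\{g:\mathcal J(y,g)<t\}$ is $O(t^c)$ for some $c>0$, uniformly in $y$.

Write $T=\sum T_l$, where $\mathcal J\asymp2^{-l}$ on the support of the amplitude of $T_l$. The norm of $T_l$ is $O(2^{-cl})$ on $L^\infty$ and $O(1)$ on $L^1$. So it decays exponentially on $L^p$. A derivative in $y$ can be traded for a derivative in $g$ after dividing by $\mathcal J$. So $T_l:L^p\to W^{1,p}$ has norm $O(2^{Cl})$.

By interpolation, $T:L^p\to W^{2\epsilon,p}$ is bounded for some $\epsilon>0$. Interpolating this with $T:W^{2r,p}\to W^{2r,p}$ gives the lemma.
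\end{proof}

\subsection{Square integrability}

\begin{proposition}\label{L2}
There is a continuous embedding $\cH\subset\cE$. The operators $H_{x,\bar x,\la}$ are bounded and normal on $\cH$, and $H_\bx$ is compact. Every eigenvector of $H_\bx$ in $\cE$ with nonzero eigenvalue lies in $\cH$.
\end{proposition}

\begin{proof}
Let $B_p$ be the space of measurable half-densities on $\Bun^\circ$ which are of class $L^p$ on $U_0$. By Lemma \ref{deep}, $B_p\subset B_1\subset\cE$. A relatively compact chart covering $U_0$ gives a complete norm on $B_p$. It has the form $\|\xi\|^p=\int_{\Bun^\circ}|\xi|^pw$, with a weight $0<w\le\infty$.

Take $1<p<p_k$. Lemmas \ref{deep} and \ref{smooth} and Rellich's theorem show that $H_\bx$ is compact on $B_p$. Any $\xi\in\cE$ has finite order on $U_k$, so the same lemmas give $H_\bx^l\xi\in B_p$ for large $l$.

{\it Step 1: $B_p$ is nonzero on each component of $\Bun$.} Let $\theta$ be a nonzero real section of $K_\Bun^{-N}$ on this component. The generalized densities $|\theta|^\zeta$ continue meromorphically in $\zeta$. By Lemma \ref{deep}(i), the order at $\zeta=-1/2N$ is the same on all $U_k$. So the leading Laurent coefficient is a nonzero $\xi\in\cE$. By Corollary \ref{nonzero} and Baire's theorem, there is $\bx$ with $H_\bx^l\xi\ne0$ for all $l$.

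{\it Step 2: $w<\infty$ almost everywhere.} Given $P\in U_0$, take a generic modification $Q\in\Bun^\circ$. The submersion criterion above is symmetric in $P$ and $Q$. Hence there are small charts $O_P,O_Q$ around them and $c>0$ such that for every measurable $\xi\ge0$
\begin{equation}\label{harnack}
H_\bx\xi\ge c\int_{O_Q}\xi\ \ \text{ on }O_P,\qquad H_\bx\xi\ge c\int_{O_P}\xi\ \ \text{ on }O_Q .
\end{equation}
Since $H_\bx$ preserves $B_p$, the set $\{w<\infty\}$ has zero or full measure in $O_P$. Now use Step 1 and the connectedness of the intersection of $U_0$ with each component.

{\it Step 3.} Trivialize half-densities by $w^{1/(2-p)}$. Then $B_p$ and $\cH$ become $L^p$ and $L^2$ of the same measure, and $H_\bx$ is symmetric. Being compact on $L^p$, it is compact on the dual space and on $L^2$, with the same eigenvectors for nonzero eigenvalues (\cite{Da}, Section 4.2). An eigenvector in $\cE$ with nonzero eigenvalue lies in $B_p$, hence in $\cH$.

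For $p$ close to $1$, the operator $H_{x,\bar x,\la}$ and its transpose $H_{x,\bar x,\la^*}$ are bounded on $B_p$, hence on $\cH$. Finally, \eqref{harnack} applied to $|\psi|$, $\psi\in\cH$, shows that $\cH\subset B_1$. The Hecke operators on $\cH$ and on $\cE$ are given by the same convergent integrals. So they agree, and in particular they commute on $\cH$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i),(ii)}
The compact self-adjoint operators $H_\bx$ have no common kernel, by Corollary \ref{nonzero}. So $\cH$ is an orthogonal sum of finite dimensional joint eigenspaces of the $H_{x,\bar x,\la}$. By Proposition \ref{L2}, each is a full joint eigenspace in $\cE$. It is therefore stable under $\cA$, $\Phi(x)$ and $y(x)$. By Lemma \ref{miura}, $\cA$ and $\Phi(x)$ act on it by scalars. This proves (i).

A joint eigenvector of the $y(x)$ in $\cH_{\chi,\Phi}$ gives points $y_i\in Y_{\sigma_i}$ with $c_iy_i=y_i$ and $\pi(y_i)=u_i$. By Lemma \ref{orbits}(i), this proves (ii). \qed

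\medskip
We call an L-oper {\bf spectral} if $\cH_{\chi,\Phi}\ne0$. By Lemma \ref{miura} and Proposition \ref{L2}, this is equivalent to the existence of a joint eigenvector in $\cE$ with eigenvalue $(\chi,\Phi)$.

We say that an L-oper has {\bf type} $(J_1,\dots,J_n)$ if there are $y_i\in Y_{J_i}\subset Y_{\sigma_i}$ with $c_iy_i=y_i$ and $\pi(y_i)=u_i$. Every balanced L-oper has a type.

\section{The monodromy of L-opers}\label{S4}

Fix a non-real point $x_0$ and a path from $x_0$ to $\bar x_0$. Let ${\rm Rep}$ be the smooth variety of irreducible homomorphisms $\pi_1(X,x_0)\to\Gv$. Opers are irreducible \cite{BD}. So an L-oper defines a point $(\varrho,\Phi(x_0))\in{\rm Rep}\times\Gv\delta$ up to conjugation, which we call its {\bf monodromy}.

\subsection{The spectrum is Zariski closed}
We use the following consequences of the de Rham and Betti geometric Langlands equivalences \cite{GLC}.

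\begin{enumerate}
\item For $\varrho\in{\rm Rep}$ there is a perverse Hecke eigensheaf $\mathcal F_\varrho$, and every eigensheaf with the same eigenvalue is a multiple of it.
\item The $D$-module $\mathcal M_\chi$ defined by the quantum Hitchin equations is a nonzero regular holonomic Hecke eigensheaf.
\item Over an affine open ${\rm Spec}\,S\subset{\rm Rep}$, the $\mathcal F_\varrho$ are the derived fibers of an eigensheaf $\mathcal F_S$ of $S$-modules with nilpotent singular support. It corresponds to the direct image of the structure sheaf of ${\rm Spec}\,S$.
\end{enumerate}

We label the sheaves so that, up to shift, ${\rm Sol}(\mathcal M_\chi)$ is a multiple of $\mathcal F_\varrho$ when $\chi$ has monodromy $\varrho$. The stalks of $\mathcal F_S$ are perfect over $S$. Indeed, a stalk functor on nilpotent sheaves is corepresented by a compact object. This corresponds to a coherent complex, which is perfect on the irreducible locus. So $\mathcal F_S$ is constructible over $S$.

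\begin{proposition}\label{closed}
There is a closed subvariety $\mathcal Z\subset{\rm Rep}\times\Gv\delta$ such that an L-oper is spectral if and only if its monodromy lies in $\mathcal Z$.
\end{proposition}

\begin{proof}
We work over ${\rm Spec}\,S$. For a finitely generated $S$-module $Q$, put
$$
E(U,Q)=H^0(U,\,i^!\mathcal F_S\otimes^L_SQ).
$$
The shift and the sign twist are chosen so that \eqref{Kash} computes solutions in generalized half-densities. If $\varrho$ is the monodromy of $\chi$, then the $\chi$-eigenspace in $\cE(U)$ is a nonzero multiple of $E(U,\C_\varrho)$.

On a relatively compact semialgebraic open subset of a chart, $R\Gamma(i^!\mathcal F_S)$ is perfect. Its fibers lie in degrees $\ge0$, by perversity and \eqref{Kash}. So there $E(\cdot,Q)={\rm Hom}_S(N,Q)$ for a finitely generated module $N$. Imposing the descent conditions replaces $N$ by a quotient. Hence $E(U_k,Q)={\rm Hom}_S(N_k,Q)$ with $N_k$ finitely generated.

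A cycle turns a solution of a $D$-module into a solution of its Hecke transform, by pullback, product with the cycle, and integration along proper fibers. Under \eqref{Kash} these become pullback, cup product and proper pushforward of cohomology classes with supports. They are defined for all complexes of sheaves. Composing with the eigensheaf isomorphism, we get for each $F\in\C[\Gv\delta]$ a map $\widehat F:E(U_{k+l},Q)\to E(U_k,Q)$, natural in $Q$, with $l$ depending on $F$. The eigensheaf isomorphism for $\mathcal M_\chi$ is given by the sections in Theorem \ref{BD}. So for an oper, $\widehat F$ is the operator $F(\Phi(x_0))$.

Fix generators $F_j$ of $\C[\Gv\delta]$. Let $\mathcal Z_k$ be the set of $(\varrho,u)$ for which some nonzero $\xi\in E(U_{k+l},\C_\varrho)$ satisfies $\widehat F_j\xi=F_j(u)\xi$ on $U_k$ for all $j$. By Yoneda's lemma, $\mathcal Z_k$ is the support of a quotient of $N_{k+l}\otimes\C[\Gv\delta]$. So it is closed.

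For an oper these spaces of solutions are finite dimensional, and they decrease with $k$ by Lemma \ref{deep}(i). Hence $\mathcal Z=\bigcap_k\mathcal Z_k$ has the required property.
\end{proof}

\subsection{Irreducibility}

\begin{proposition}\label{irred}
Assume that $\g\ge3$ or $G\ne PGL_2$. Then the monodromies of L-opers of a given type lie in an irreducible subvariety of dimension at most $d+\dim G$.
\end{proposition}

\begin{proof}
The group $\pi_1(X/\tau)$ has $\g+1$ generators and one relation,
$$
\prod_j[a_j,b_j]\prod_i\gamma_i=1\qquad\text{or}\qquad\prod_je_j^2\prod_i\gamma_i=1 .
$$
Let $R$ be the variety of solutions with $a_j,b_j,\gamma_i\in\Gv$ and $e_j\in\Gv\delta$, together with points $y_i\in Y_{J_i}$ fixed by $z_i\gamma_i$. Here $z_i$ is the central element in the definition of $c_i$. Given a point of $R$, pull the local system back to $X$ cut along the ovals, and reglue it by $\pi(y_i)^{\pm1}$. This gives a morphism from $R$ whose image contains all the monodromies in question.

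The stabilizers in $Y_{J_i}$ are connected, so the pairs $(y_i,\gamma_i)$ form a smooth irreducible variety of dimension $\dim G$. Hence every component of $R$ has dimension at least $\g\dim G=d+\dim G$. Spread $R$ out over a finitely generated ring. By the Lang--Weil estimates, it suffices to show that $|R(\mathbb F)|\sim|\Gamma|^{\g}$. Here $\Gamma=\Gv(\mathbb F)$, and $\mathbb F$ runs over the finite extensions of any residue field in a dense open set.

By Lang's theorem there are $|\Gamma|$ pairs $(y_i,\gamma_i)$ over $\mathbb F$. Frobenius' formula gives
$$
|R(\mathbb F)|=|\Gamma|^{\g}\sum_{\psi\in{\rm Irr}\,\Gamma}\psi(1)^2\prod_{x}\frac{\mathbb E\,\psi(x)}{\psi(1)},
$$
where $x$ runs over the factors of the relation and $\mathbb E$ denotes the average. We have $\mathbb E\,\psi([a,b])=\psi(1)^{-1}$. The average $\mathbb E\,\psi(e^2)$ is a twisted Frobenius--Schur indicator, of absolute value at most $1$. Finally, $|\mathbb E\,\psi(\gamma_i)|$ is the multiplicity of $\psi$ in functions on $Y_{J_i}(\mathbb F)$. Since $Y_{J_i}$ is spherical, this is bounded independently of $\psi$ and $\mathbb F$, by the main theorem of \cite{Sh}.

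So the nontrivial characters contribute $O\big(\sum_{\psi\ne1}\psi(1)^{1-\g}\big)$. By \cite{LS}, Theorem 1.1, this tends to $0$ if $\g-1>2/h$, where $h$ is the Coxeter number.
\end{proof}

\section{Asymptotics of opers}\label{S5}

Let $t\to+\infty$ along a sequence. We say that opers $\chi_t$ have {\bf asymptotics} $q\in\Hitch$ if their coefficients of degree $j$, divided by $t^j$, tend to the components of $q$. A gauge transformation by a power of $t$ then brings $\chi_t$ locally to the form $\partial+t\,m_t(z)$, where $m_t$ tends to the Kostant section of $q$.

\subsection{WKB approximation}

\begin{lemma}\label{wkb}
Let $\fm\supset\ft$ be a Levi subalgebra of a reductive Lie algebra. Consider a connection $\partial+a+r$ on a domain, with $a$ valued in $\ft$ and $r$ bounded. Suppose that for each root $\alpha$ outside $\fm$, the operator $\partial+\alpha(a)$ has a right inverse on bounded holomorphic functions, of norm at most $\epsilon/\|r\|$. If $\epsilon$ is small, then a gauge transformation $1+O(\epsilon)$ takes the connection to $\partial+a+r'$, where $r'$ is valued in $\fm$ and $\|r'\|=O(\|r\|)$.
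\end{lemma}

\begin{proof}
For $\eta$ valued in $\fm^\perp$ put $\zeta=\eta'+[a,\eta]$. Then
$$
e^{-\eta}(\partial+a+r)e^\eta=\partial+a+\frac{1-e^{-\ad\eta}}{\ad\eta}\,\zeta+e^{-\ad\eta}r .
$$
Express $\eta$ through $\zeta$ by the right inverse. The vanishing of the $\fm^\perp$-component becomes a fixed point equation for a contraction of a ball $\|\zeta\|\le C\|r\|$.
\end{proof}

\begin{corollary}\label{disc}
Let $m_t\to m$ near $0$, with $m(0)$ regular semisimple. Then on a small disc, bounded gauge transformations take $\partial+t\,m_t$ to $\partial+t\,a_t$, where $a_t$ is valued in $\ft$ and tends to a diagonalization of $m$. The radius depends only on a bound for $m$ and on the conjugacy class of $m(0)$.
\end{corollary}

\begin{proof}
Diagonalizing $m_t$ gives $\partial+t\,a_t+O(1)$. In the coordinate $w=\int\alpha(a_t)dz$ a small disc is convex. Invert $\partial_w+t$ by integrating along segments from the point where $\Re w$ is smallest. The norm of this inverse is bounded by the diameter. Apply Lemma \ref{wkb} with $\fm=\ft$.
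\end{proof}

\subsection{Periods and dimension}
Suppose that the cameral curve of $q$ is smooth. It is then connected, and it carries a tautological $\ft$-valued form $a$. Let ${\rm rk}(q)$ be the dimension of the $\mathbb Q$-span of the periods of the forms $\Re\alpha(a)$, where $\alpha$ runs over the roots.

The derivative of the class of $a$ with respect to $q$ embeds $\Hitch$ into the holomorphic forms on the cameral curve \cite{HHP}. So the real periods define locally an immersion. Consequently, {\it ${\rm rk}(q)\ge d$ for almost all $q$ in any real submanifold of dimension $d$.}

\begin{proposition}\label{rank}
Let $Z$ be a subvariety of the $\Gv$-character variety of $X$. If opers with monodromy in $Z$ have asymptotics $q$, then $\dim Z\ge{\rm rk}(q)$.
\end{proposition}

\begin{proof}
Take limits in $t$ along a non-principal ultrafilter. Let $\Omega$ be Robinson's field: the sequences $b=(b_t)$ with $|b|:=\lim|b_t|^{1/t}<\infty$, modulo those with $|b|=0$. It is algebraically closed and spherically complete \cite{Lu}, and its valuation is trivial on $\C$.

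The adjoint monodromies make $V=\mathfrak g^\vee\otimes\Omega$ a representation of $\pi_1(X)$. Evaluation of horizontal sections at points $x$ of the universal cover gives a continuous equivariant family of norms $\|\cdot\|_x$ on $V$. Call such a family {\it flat} if locally, away from the branch points,
\begin{equation}\label{flat}
\|v\|_x=\max_j|l_j(v)|\,e^{h_j(x)},
\end{equation}
with $l_j$ a basis of the dual space and $h_j$ harmonic. By Corollary \ref{disc} our family is flat, and the $dh_j$ are the forms $\Re\alpha(a)$ together with some zeros.

{\it Claim. Let $F\subset\Omega$ be a spherically complete subfield. The restriction of a flat family to a finite dimensional invariant $F$-subspace $V'$ is flat over $F$, and its forms $dh_j$ are among the original ones.}

Indeed, finite dimensional $F$-subspaces of $\Omega$ have orthogonal bases. So \eqref{flat} holds on $V'$ with finitely many $F$-linear forms $l_j$, possibly dependent, and with the original $h_j$ shifted by constants. The logarithm of the induced norm of a fixed generator of $\det V'$ equals
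$$
\max_I\Big(\log|\det(l_j)_{j\in I}|+\sum_{j\in I}h_j(x)\Big).
$$
This function is continuous and subharmonic, and $\pi_1(X)$ changes it by constants. Since $X$ is compact, it is harmonic. By the maximum principle, a set $I$ which attains the maximum at one point attains it on the whole disc. By Cramer's rule, the terms with $j\notin I$ can then be dropped from \eqref{flat}. This proves the claim.

If $F=\Omega$, the common kernel of the $l_j$, $j\in I$, is an orthogonal complement to $V'$. So $V/V'$ is flat, with the remaining $h_j$. Hence some irreducible subquotient $V_1$ of $V$ is flat with a nonconstant $h_j$.

The character of $V$ comes from a point of $Z(\Omega)$. So $V_1$ is defined over an algebraically closed subfield of transcendence degree $\le\dim Z$ over $\C$. The value group $\Gamma\subset\R$ of this field is a $\mathbb Q$-vector space of dimension $\le\dim Z$. By Kaplansky's theorem, $\Omega$ contains a spherically complete immediate extension $F$ of this field. Write $V_1=V'\otimes_F\Omega$ and apply the claim to $V'$.

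Some $h_j$ of $V'$ is nonconstant. Otherwise the norm on $V'$ would be independent of $x$, and would extend to an invariant norm on $V_1$. Its squared distance to $\|\cdot\|_x$ in the building of norms on $V_1$ would be a continuous function on $X$, strictly subharmonic outside a finite set. This is impossible.

The set of values of $\log\|\cdot\|_x$ on $V'\setminus0$ is $\bigcup_j(h_j(x)+\Gamma)$. As $\Gamma$ is countable, the finite set of germs $h_j$ modulo $\Gamma$ is intrinsic. So it is permuted by analytic continuation along loops. It follows that, for some root $\alpha$, all periods of $\Re\alpha(a)$ lie in $\Gamma$. By $W$-equivariance this holds for all roots, and ${\rm rk}(q)\le\dim Z$.
\end{proof}

\section{Completeness}\label{S6}

Fix a type $(J_1,\dots,J_n)$ and assume the hypotheses of Theorem \ref{main}(iii). We will find spectral L-opers of this type whose asymptotics has rank at least $d$.

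Identify $\ft$ with a Cartan subalgebra of ${\rm Lie}\,G$ by the Killing form, and let
$$
\fc_J=\{a\in\ft:\ \bar a=w_Js(a)\}.
$$
If $Y_J\subset Y_\sigma$, then $\fc_J$ is conjugate to a Cartan subalgebra of the real form $\sigma$. Indeed, $\sigma$ has a real parabolic subgroup of type $J$. By Lemma \ref{orbits}(ii), the derived group of its Levi factor has a compact Cartan subgroup.

\subsection{Real quadratic differentials}

\begin{lemma}\label{signs}
(i) There is a real quadratic differential with any prescribed strict signs on the ovals.

(ii) Suppose that two sign patterns agree on some ovals, fewer than $2\g-2$ in number, and choose a point $x_i$ on each of these. Then the patterns are realized by differentials $q',q''$ with $q'(x_i)=q''(x_i)$.
\end{lemma}

\begin{proof}
Let $\nu\ne0$ be a finitely supported real measure on the ovals which annihilates all quadratic differentials. Suppose that it has the prescribed signs, with at most one exceptional point on each oval. By Serre duality, $\nu$ gives the residues of a real meromorphic vector field with simple poles. This field has a zero between any two consecutive poles with residues of the same sign. Since its degree is $2-2\g$, there are at least $\g-1$ exceptional points.

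If (i) failed, the separation theorem for convex sets would give such a $\nu$ with no exceptional points.

If (ii) failed, it would give annihilating measures $\nu'=\mu'+\sum b_i\delta_{x_i}$ and $\nu''=\mu''-\sum b_i\delta_{x_i}$. Here $\mu',\mu''$ have the prescribed signs and are not both zero. Then $\nu',\nu''$ are not both zero; say $\nu'\ne0$. It is exceptional at $\g-1$ of the $x_i$. At those points $\nu''$ is nonzero and has the prescribed sign. So $\nu''$ is exceptional at $\g-1$ other points $x_i$, a contradiction.
\end{proof}

\subsection{Real Higgs fields}
Let $\Hitch_\R$ be the space of real points of the Hitchin base. It has dimension $d$.

\begin{lemma}\label{q0}
There is $q^0\in\Hitch_\R$ which near each $C_i$ is the image of a periodic holomorphic function $a^0(z)\in\ft$ with the following properties:

(a) $a^0(x_i)\in\fc_{J_i}$ for some $x_i\in C_i$;

(b) there is a real $\gamma\in\ft_{J_i}$ such that $\alpha(\gamma)\Im\alpha(a^0)>0$ on $C_i$, for every root $\alpha$ which is nonzero on $\ft_{J_i}$.
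\end{lemma}

\begin{proof}
By Lemma \ref{orbits}(ii), the involution $w_{J_i}$ is a product of reflections in orthogonal $s$-fixed roots. Suppose first that there are orthogonal $s$-fixed roots $\beta_1,\dots,\beta_k$ such that each $w_{J_i}$ is conjugate under $W^s$ to $\prod_{j\in I_i}s_{\beta_j}$ for some set $I_i$.

Choose real quadratic differentials $q_j$, negative on $C_i$ if $j\in I_i$ and positive otherwise. For small $\epsilon>0$ put
$$
a^0=\sum_j\epsilon^j\sqrt{q_j}\,\beta_j,\qquad\gamma=\sum_{j\in I_i}\epsilon^j\beta_j,
$$
with $\Im\sqrt{q_j}\ge0$ on $C_i$. The $W$-invariants of $a^0$ are polynomials in the $q_j$, so they define a point $q^0$. After the conjugation, (a) holds at every point of $C_i$. Property (b) holds because the first $j\in I_i$ with $\alpha(\beta_j)\ne0$ dominates.

Such roots exist in the following cases. In simply laced types the $s$-fixed roots form a simply laced system, in which all maximal orthogonal sets are conjugate. For $G_2$ take any orthogonal pair. For $F_4$ take $e_1,e_2,e_3\pm e_4$; these give all eight classes of elements of order $\le2$.

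In types $B_N$ and $C_N$, an involution is determined up to conjugacy by its numbers $(a,b)$ of sign changes and transpositions. For odd $N$, the roots $e_{2j-1}\pm e_{2j}$ and $e_N$ give all classes. For $N=2m$, the roots $e_{2j-1}\pm e_{2j}$ $(j<m)$, $e_{N-1}$, $e_N$ give all classes except $(0,m)$.

There remains the case where $N=2m$ and some $w_{J_i}$ has class $(0,m)$. Here $\g\ge3$. Use the roots $e_{2j-1}\pm e_{2j}$, $j\le m$, which give all classes with $a$ even. On an oval with $a$ odd, realize the class $(a+1,b)$ by a set $I_i$ containing the last two roots $e_{N-1}\pm e_N$.

There are at most $\g<2\g-2$ such ovals. So by Lemma \ref{signs}(ii) we can make the last two differentials equal at a point $x_i$ on each of them. Give these two terms the same power of $\epsilon$. Then on such an oval $\gamma$ and $a^0(x_i)$ have no $e_N$-component, so $\gamma\in\ft_{J_i}$ and (a) holds. Property (b) still holds, because a root which is nonzero on $e_{N-1}$ cannot take values of opposite signs on $e_{N-1}\pm e_N$.
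\end{proof}

\begin{lemma}\label{higgs}
Arbitrarily close to $q^0$ there is $q\in\Hitch_\R$ such that:

(i) $q(x_i)$ is the image of a regular element $a_i\in\fc_{J_i}$ close to $a^0(x_i)$, and $\Re a_i$ is killed only by roots in the span of $J_i$;

(ii) $q$ is the image of a covector $\phi\in T^*\Bun^\circ$;

(iii) the cameral curve of $q$ is smooth, and the image $q_*$ of $-i\phi$ has ${\rm rk}(q_*)\ge d$.
\end{lemma}

\begin{proof}
By Lemma \ref{signs}(i), evaluation of real quadratic differentials at $x_1,\dots,x_n$ is surjective. The same follows for differentials of higher degree, by multiplying by powers of a one-form. So $q^0$ lies in the closure of the open set of $q$ which satisfy (i) and have smooth cameral curve. Take such a $q$. The Hitchin section gives a real Higgs bundle over $q$, which is quasi-split on all ovals.

Let $L\subset G$ be the centralizer of $\ft_{J_i}$. By (b), near $C_i$ the section $q$ lifts to the locus where $\ft/W_L\to\ft/W$ is \'etale. So the center $Z(L)$ acts on the Higgs bundle near $C_i$.

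The centralizer of the Higgs field at $x_i$ is a real torus $T$ with Lie algebra $\fc_{J_i}$. Since this Cartan subalgebra occurs in $\sigma_i$, the class of $\sigma_i$ in $H^1(\R,G)$ comes from $H^1(\R,T)$. The imaginary roots of $T$ are those in the span of $J_i$, and none of them is a root of $L$. So the Galois group permutes a set of simple roots of $L$, and $H^1(\R,T/Z(L))=1$. Thus $\sigma_i$ comes from a cocycle in $Z(L)$.

Cut the Higgs bundle along each $C_i$ and reglue it by this cocycle. The result is a real Higgs bundle over $q$ with the forms $\sigma_1,\dots,\sigma_n$.

Since the cameral curve is smooth, the Hitchin map is a submersion at this point. Higgs fields on regularly stable bundles are Zariski dense in the stack of Higgs bundles (\cite{BD}, Section 2.1). So almost every nearby real Higgs bundle satisfies (i)--(iii).
\end{proof}

\subsection{Spectral opers with prescribed asymptotics}
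Fix $q$ and $\phi$ as in Lemma \ref{higgs}, with $q$ sufficiently close to $q^0$. Normalize the coordinate near $C_i$ by $z(x_i)=0$, and fix a small $b>0$.

\begin{lemma}\label{quasi}
There are spectral L-opers $(\chi_t,\Phi_t)$ with asymptotics $q_*$ such that near each oval the jump at $z=0$ and the value of $\Phi_t$ at $z=ib$ grow at most polynomially in $t$.
\end{lemma}

\begin{proof}
In coordinates $y$ on $\Bun^\circ$ centered at the base point of $\phi$, let
$$
v_t=t^{d/4}\eta(\sqrt t\,y)\,e^{\pm it\langle\phi,y\rangle},
$$
where $\eta$ is a bump function of norm $1$. Let $D_j$ be the generators of $\cA$, of orders $d_j$. Their symbols are the Hitchin Hamiltonians. For the appropriate sign, the transposed operators satisfy $\|(t^{-d_j}D_j^{\rm tr}-q_{*,j})v_t\|=O(t^{-1/2})$.

Let $\psi_k$ be an orthonormal eigenbasis of $\cH$ with opers $\chi_k$, and put $p_k=|\int\psi_kv_t|^2$. Then
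$$
\sum_kp_k=1,\qquad\sum_kp_k\,|t^{-d_j}\chi_k(D_j)-q_{*,j}|^2=O(t^{-1}).
$$
A coordinate $T$ of the jump or of $\Phi(ib)$ is a continuous operator on $\cE$. So $|\int(T\psi)v_t|\le Ct^N\|\psi\|$ for $\psi\in\cH$. Its eigenvalues therefore satisfy $\sum_kp_k|T_k|^2\le C^2t^{2N}$. Chebyshev's inequality gives an index $k=k(t)$ with all the required bounds.
\end{proof}

\begin{proposition}\label{type}
For large $t$, the L-oper $(\chi_t,\Phi_t)$ has type $(J_1,\dots,J_n)$.
\end{proposition}

\begin{proof}
Fix an oval and drop the index $i$. By Theorem \ref{main}(ii) there is $y\in Y_\sigma$ with $cy=y$ and $\pi(y)=u$. We verify the hypotheses of Lemma \ref{orbits}(iv) in a suitable frame. All gauge transformations below grow at most polynomially in $t$.

{\it Step 1: along the oval.} Let $M\subset\Gv$ be the centralizer of $\ft_J$. Let $P^\pm$ be the opposite parabolic subgroups with Levi factor $M$ defined by $\pm\gamma$. The Kostant section of $-ia^0$ is conjugate to $-ia^0+\epsilon f$, for any $\epsilon>0$. So for $q$ close to $q^0$ and large $t$, the oper takes the form $\partial+t(-ia^0+O(\epsilon))$ on a thin annulus.

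Let $\alpha$ be a root outside $M$. By (b), integration along horizontal circles inverts $\partial-it\alpha(a^0)$ with norm $O(1/t)$. So if $\epsilon$ is small, Lemma \ref{wkb} lets us assume that the error term lies in ${\rm Lie}\,M$. Then $c\in M$. By (b) again, $c$ is contracting on the nilradical of one of $P^\pm$ and expanding on the other.

The hyperbolic part of $c$ thus defines opposite parabolic subgroups contained in $P^\pm$. They are normalized by $u$, which commutes with $c$. The element $\dot w_J\delta$ centralizes $\ft_J$, so $uP^\pm u^{-1}$ is $\Gv$-conjugate to $P^\pm$. Conjugate parabolic subgroups containing a common parabolic subgroup coincide. Hence $u$ normalizes $P^\pm$, and $u\in M\dot w_J\delta$. So $u$ centralizes $\ft_J$. Since $\pi$ is finite, $\exp\ft_J$ fixes $y$.

{\it Step 2: across the oval.} Pass to a subsequence and apply Corollary \ref{disc} in the group $M$. Near $z=0$ the connection becomes $\partial-it\,a_t(z)$, and $y$ is still fixed by $\exp\ft_J$. Since $\ft/W_M\to\ft/W$ is \'etale at $a^0(0)$, we may assume that $a_t(0)$ tends to the element $a$ of Lemma \ref{higgs}(i). By Lemma \ref{orbits}(iii) we may also assume that $\nu=\Re a$ is dominant. Note that $s\nu=\nu$.

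Write $u=g_0\delta$ and $\Phi(ib)=g\delta$. Horizontality gives
$$
g=e^{-t\eta_1}g_0\,e^{t\,s(\eta_2)},\qquad\eta_1,\eta_2=ba+O(b^2)+o(1).
$$
Let $\la$ be an interior element of $\Lambda_J^+$. Every other weight $\mu$ of $V_\la$ satisfies $(\la-\mu)(\nu)>0$. The $\mu$-components are related by
$$
(g^{-1}v_\la)_\mu=e^{t(\la(\eta_1)-\mu(s\eta_2))}\,(g_0^{-1}v_\la)_\mu .
$$
Since $g^{-1}$ grows polynomially, $(g_0^{-1}v_\la)_\mu$ is exponentially small for $\mu\ne\la$. Since $g_0$ grows polynomially, the vector $g_0^{-1}v_\la$ is not exponentially small. So its $\la$-component $\Delta_\la(u)$ is nonzero, and $y\in Y_J$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(iii)}
Let $\mathcal Z'\subset{\rm Rep}\times\Gv\delta$ be the Zariski closure of the monodromies of spectral L-opers of type $(J_1,\dots,J_n)$. By Lemma \ref{quasi} and Propositions \ref{type} and \ref{rank}, its image in the character variety has dimension at least ${\rm rk}(q_*)\ge d$. The group $\Gv$ acts on $\mathcal Z'$ with finite stabilizers, so $\dim\mathcal Z'\ge d+\dim G$.

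By Proposition \ref{irred}, $\mathcal Z'$ then contains the monodromy of every L-oper of this type. By Proposition \ref{closed}, $\mathcal Z'\subset\mathcal Z$, so every such L-oper is spectral. Since the type was arbitrary, every balanced L-oper is spectral. \qed

\end{document}
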